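\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rk}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathscr L}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Superpolynomial growth of anisotropic minimal graphs]{Entire solutions of superpolynomial growth for equations of minimal surface type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Euler--Lagrange equation
\[
\sum_{i,j=1}^n\Phi_{ij}(\nabla u,-1)\,u_{ij}=0
\]
of a parametric elliptic functional. For every $n\ge6$ we construct a smooth, even, uniformly elliptic integrand $\Phi$ and a solution on all of $\R^n$ such that
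\[
\exp(R^{c})\le\sup_{B_R}|u|\le\exp(R^{C})\quad\text{for large }R.
\]
Thus the polynomial growth conjecture for entire minimal graphs is false in the class of equations of minimal surface type. The graph is asymptotic to a cylinder over a minimizing cone, and its growth is determined by the tails of the two Hardt--Simon leaves of that cone.
\end{abstract}
\maketitle

\noindent\textbf{KEYWORDS:} Anisotropic minimal graphs; Bernstein problem; Growth at infinity; Hardt--Simon foliation.

\noindent\textbf{MSC:} 35B08, 35B40, 35J93, 49Q05

\section{Introduction}

By an \emph{elliptic integrand} on $\R^{n+1}$ we mean an even, one-homogeneous function $\Phi$ such that, away from the origin, $\Phi$ is positive and smooth and $D^2(\Phi^2)$ is positive definite. It assigns the energy $\int_\Sigma\Phi(\mathbf n)$ to a hypersurface $\Sigma$ with unit normal $\mathbf n$. The graph of a function $u$ is a critical point exactly when
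\begin{equation}\label{eq}
\sum_{i,j=1}^n\Phi_{ij}(\nabla u,-1)\,u_{ij}=0,
\end{equation}
and it is then a minimizer. Equations of the form \eqref{eq} are said to be of minimal surface type. The choice $\Phi(\xi)=|\xi|$ gives the minimal surface equation.

The dimensions in which nonlinear entire solutions exist are known. For the area functional there are none if $n\le7$, and Bombieri, De Giorgi and Giusti \cite{BDG} found one for $n=8$. For general integrands, Jenkins \cite{J} and Simon \cite{Si77} proved that there are none for $n=2$ and $n=3$. Mooney \cite{Mo} found an integrand admitting a quadratic solution for $n=6$. Mooney and Yang \cite{MY2} obtained solutions of subquadratic growth for $n=4$, modeled on the cone that Morgan \cite{Mor} had shown to minimize an elliptic functional.

How fast an entire solution can grow is much less understood. A conjecture going back to Bombieri and Giusti \cite{BG} says that entire minimal graphs have polynomial growth. Simon \cite{Si89} constructed many further examples, and confirmed the conjecture under regularity and strictness assumptions on a tangent cylinder at infinity. As far as we know, every entire solution of an equation \eqref{eq} found so far grows polynomially, and it has been undecided whether this is forced by the structure of the equation. We show that it is not.

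\begin{thm}\label{main}
Let $n\ge6$. There exist an elliptic integrand $\Phi$ on $\R^{n+1}$, a solution $u\in C^\infty(\R^n)$ of \eqref{eq}, and constants $0<c<C$ such that for all large $R$,
\[
\exp(R^{c})\le\sup_{B_R}|u|\le\exp(R^{C}).
\]
\end{thm}

\begin{rk}
Our integrand is not the area integrand, and we do not decide the original conjecture. The theorem shows that a proof of it must use more than ellipticity and minimality. The cone in our example has an isolated singularity and is strictly stable and minimizing. On one side it fails to be strictly minimizing, in the sense that the Hardt--Simon leaf \cite{HS} on that side decays at the faster of the two possible rates.
\end{rk}

\begin{rk}
The following formal computation explains the construction and is not used in the proof. We arrange that the two leaves approach the cone $\{|x'|=|x''|\}\subset\R^3\times\R^3$ like $r^{-1/2}$ and $r^{-5/2}$. Regard the height $t=x_7$ as a time, and write the displacement of $\{u=t\}$ from the cone as $r^{-1/2}F(r,t)$. To first order $F$ is harmonic in $\R^4\times\R$, and the two families of leaves are $F=-a$ and $F=B/r^2$. If the level set at height $t>0$ is close to the leaf of parameter $B(t)$, then
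\[
F\approx \frac{B}{r^2}+\frac{B''}{2}\log\frac tr-a(t).
\]
Matching at the core $r\sim B^{2/7}$, and treating the half-line $\{r=0,\,t>0\}$ as a source for $F$, we get
\[
\tfrac12B''\log\big(t/B^{2/7}\big)\approx a,\qquad a'\approx \tfrac12Bt^{-3}.
\]
Hence $a\sim(\log t)^{7/6}$. The level set at height $-t$ is at distance $a^{2/3}$ from the origin, which suggests that $\log\sup_{B_R}|u|$ is of order $R^{9/7}$. We prove the two relations only up to constants.
\end{rk}

The guiding idea comes from type II blow-up for supercritical flows, in the form used by Yi \cite{Yi} for the Yang--Mills heat flow after Merle, Rapha\"el and Rodnianski \cite{MRR}. One modulates the scale of a stationary state, corrects the profile by inverting the linearized operator on the scaling mode, and reads off the law of the scale from the tails. Here that law turns into a growth rate. It contains a logarithm because the scaling mode just fails to be square integrable, as in the lowest equivariance class of \cite{RR}. The design of an integrand through its leaves is taken from \cite{MY1,MY2}. The iteration of a Harnack inequality obtained from barriers is in the spirit of Savin \cite{Sa}. Slices which are leaves of varying size also occur in recent constructions of singular minimal hypersurfaces \cite{Si23,Liu,HaS}.

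Section \ref{s2} constructs the integrand and studies the linearized operator. Section \ref{s3} sets up the comparison with barriers. Sections \ref{s4} and \ref{s5} estimate the tail and the core of a solution. Section \ref{s6} describes the boundary data and the bootstrap assumption, and Section \ref{s7} closes the bootstrap.

\subsection*{Notations}
We write $x=(x',x'')\in\R^3\times\R^3$, $r=|x|$ and
\[
y_1=|x'|=r\cos(\tfrac\pi4-\theta),\qquad y_2=|x''|=r\sin(\tfrac\pi4-\theta),\qquad|\theta|\le\tfrac\pi4.
\]
The \emph{cone} is $\{\theta=0\}$, and the \emph{axes} are $\{\theta=\pm\pi/4\}$. \emph{Invariant} means $O(3)\times O(3)$-invariant, and for such a function we also write $u(r,\theta)$. The gradient in $x$ is $\nabla$, the gradient in $(x,t)$ is $D$, and
\[
\Delta:=\partial_r^2+\frac3r\partial_r+\partial_t^2 .
\]
The constants $c,C>0$ and those implicit in $\lesssim$, $\simeq$ depend only on $\Phi$, unless a subscript indicates otherwise.

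\section{On the integrand and the linearized operator}\label{s2}

\subsection{Construction of the integrand}

\begin{lem}\label{ext}
An elliptic integrand $\Phi_0$ on $\R^n$ is the restriction of an elliptic integrand $\Phi$ on $\R^{n+1}$ which is even in the last variable and has the orthogonal symmetries of $\Phi_0$.
\end{lem}

\begin{proof}
Let $\chi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For small $\e$ the function $W=|\xi|^2+\chi(\e\log|\xi|)(\Phi_0^2-|\xi|^2)$ is smooth and uniformly convex. Put $\Phi^2(\xi,s)=s^2W(\xi/s)+Ks^2$. This equals $\Phi_0^2+Ks^2$ for $|s|\le|\xi|$, so it is smooth away from the origin. Its Hessian in $\xi$ is uniformly positive, so its full Hessian is positive for large $K$.
\end{proof}

By adding variables on which $u$ does not depend, we see that it suffices to prove Theorem \ref{main} for $n=6$.

\begin{lem}\label{leaves}
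There exist an invariant elliptic integrand $\Phi_0$ on $\R^6$, a number $\theta_*>0$ and functions
\[
P=r^{7/2}\varpi(\theta),\qquad Q=r^{3/2}\widetilde\varpi(\theta)
\]
with the following properties.

\textnormal{(i)} $\varpi$ and $\widetilde\varpi$ are continuous, strictly increasing and equal to $\theta+O(\theta^2)$.

\textnormal{(ii)} $P$ is smooth on $\{\theta>-\theta_*\}$ and $Q$ is $C^{2,1/3}$ on $\{\theta<\theta_*\}$. On these sets their gradients do not vanish, are parallel to $x$ only on the axes, and
\begin{equation}\label{level}
(\Phi_0)_{ij}(\nabla P)P_{ij}=0,\qquad(\Phi_0)_{ij}(\nabla Q)Q_{ij}=0.
\end{equation}

\textnormal{(iii)} Let $\psi=P$ for $\theta\ge0$ and $\psi=Q$ for $\theta\le0$. Along each level set of $\psi$, both $y_1$ and $y_2$ increase with $r$.
\end{lem}

\begin{proof}
\emph{Step 1. A family of integrands.} Let $p\colon\R\to\R$ be smooth and odd, with $p'>0$, proportional to $z$ near $0$ and near $\infty$, and equal to $z^{5/16}$ near $z=1$. Let $z(p)$ be its inverse, and define
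\[
\frac{h'(p)}{h(p)}=\frac{z}{1+pz},\quad h(0)=1,\qquad\Phi_0(\xi',\xi'')=|\xi'|\,h\Big(\frac{|\xi''|}{|\xi'|}\Big).
\]
Then $h$ is smooth and even, and $h''=hz'(p)/(1+pz)^2>0$. The function $ph(1/p)$ satisfies the same differential equation with $(p,z)$ replaced by $(1/p,1/z)$. So $\Phi_0$ is an elliptic integrand, also near $\xi'=0$.

An invariant hypersurface $y_1=y_1(y_2)$ has energy $\int y_1^2y_2^2h(y_1')\,dy_2$, up to a constant factor. Put $w=y_2/y_1$ and $y_1'=p(z)$, and let a dot denote the derivative in $\log y_2$. The Euler--Lagrange equation becomes
\begin{equation}\label{ode}
\dot w=w(1-pw),\qquad\dot z=2(w-z)(1+pz).
\end{equation}
The cone is the equilibrium $(1,1)$. Since $p'(1)=5/16$, its eigenvalues are $-3/2$ and $-7/2$. The corresponding directions have slopes $dw/dz=5/8$ (slow) and $1/8$ (fast).

The origin is a saddle, and its unstable manifold is a smooth odd curve tangent to $w=3z/2$. Along it, $w$ is a smooth odd function of $y_2$, so it describes a smooth hypersurface meeting the axis $y_2=0$. While $z<w<1$ both coordinates increase, and the diagonal cannot be reached. So this trajectory either crosses $w=1$ transversally or converges to $(1,1)$. The quantity $d=w-3z/2$ tends to $0$ at the origin and satisfies
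\begin{equation}\label{dd}
\dot d=-2d-pw^2-3(w-z)pz.
\end{equation}

\emph{Step 2. Shooting.} Choose $p_0$ as above with $p_0(1/z)=1/p_0(z)$ and $p_0\ge(2+z)/3$ on $[1/2,1]$. This is possible because $5/16<1/3$. On the line $2w=1+z$, with $z=1-\zeta$ and $0<\zeta\le1/2$, we have for $p=p_0$
\begin{equation}\label{wedge}
2\dot w-\dot z\le\Big(\frac53\zeta-\frac56\zeta^2\Big)-\Big(2\zeta-\frac43\zeta^2\Big)<0.
\end{equation}
By \eqref{dd} we have $d<0$, so the trajectory cannot meet this line at $z\le1/2$ either. Hence it converges to $(1,1)$ in the slow direction.

Next choose $p_1$ with $p_1=p_0$ on $[0.95,\infty)$ and $p_1\le0.01$ on $[0,0.9]$. Then \eqref{dd} gives $d\ge-0.02$ while $z\le0.9$ and $w\le1$. So the trajectory crosses $w=1$.

Consider $p=(1-s)p_0+sp_1$, $0\le s\le1$. Crossing is an open condition on $s$. So is convergence in the slow direction, because it is equivalent to entering the open set $\{z>0.95,\ z<w<(1+z)/2\}$, which is forward invariant by \eqref{wedge}. For some $s$ neither occurs, and we fix this $p$. The trajectory then converges to $(1,1)$ in the fast direction, and gives a leaf $S_+\subset\{\theta>0\}$. Exchanging $y_1$ and $y_2$ replaces $p(z)$ by $1/p(1/z)$, which is $p_0(z)$ on $(0,1]$. This gives a leaf $S_-\subset\{\theta<0\}$ converging in the slow direction.

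\emph{Step 3. The functions $P$ and $Q$.} The leaves are transversal to the rays from the origin, since $pw\ne1$ on them. Let $P$ be homogeneous of degree $7/2$ and a positive constant on $S_+$. Let $Q$ be homogeneous of degree $3/2$ and a negative constant on $S_-$.

Since $7/3$ is not an integer, Sternberg's theorem \cite{St} gives smooth coordinates near $(1,1)$ in which \eqref{ode} reads $\dot X=-\frac32X$, $\dot Y=-\frac72Y$. The trajectory of $S_+$ is half of the smooth curve $X=0$, on which $\theta$ is a coordinate, and $P$ is a multiple of $y_2^{7/2}Y(\theta)$. This formula extends $P$ across the cone. The trajectory of $S_-$ has the form $Y=k|X|^{7/3}$. Continued by $Y=0$, it becomes a $C^{2,1/3}$ curve, and we extend $Q$ as a multiple of $y_2^{3/2}X(\theta)$. All the level sets solve \eqref{ode}, which gives \eqref{level}. Finally we normalize $\varpi'(0)=\widetilde\varpi'(0)=1$ and extend both functions monotonically to the remaining angles.
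\end{proof}

By (i), $P$ and $Q$ have the sign of $\theta$, and
\begin{equation}\label{PQ}
|P|\simeq r^2|Q|\simeq r^{7/2}|\theta|,\qquad P=r^2Q\,(1+O(\theta)).
\end{equation}
We let $\Phi$ be the extension of $\Phi_0$ to $\R^7$ given by Lemma \ref{ext}.

\subsection{The linearized operator and two correctors}
Let $(W,q)$ stand for $(P,7/2)$ or $(Q,3/2)$, on the sets in Lemma \ref{leaves}(ii). Define
\[
\LL_Wv:=r^{q-1}\big[(\Phi_0)_{ij}(\nabla W)v_{ij}+(\Phi_0)_{ijk}(\nabla W)W_{ij}v_k\big],\qquad\kappa:=r^{q-1}\Phi_{77}(\nabla W,0).
\]
Homogeneity gives $(\Phi_0)_{ij}W_j=0$ and $(\Phi_0)_{ijk}W_k=-(\Phi_0)_{ij}$. Together with \eqref{level}, these show that $\LL_W$ commutes with multiplication by functions of $W$. Consequently
\begin{equation}\label{tang}
\LL_W[G(r,W)]=\alpha(\theta)G_{rr}+\beta(\theta)\frac{G_r}{r}.
\end{equation}
Off the axes $\alpha>0$. On the axis $\alpha=0$ and $\beta=r^{q-1}\operatorname{tr}D^2\Phi_0(\nabla W)>0$. The coefficients $\alpha,\beta,\kappa$ are smooth for $P$ and $C^{0,1/3}$ for $Q$.

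The values $\alpha(0)=:\alpha_0$ and $\kappa(0)$ are the same for $P$ and $Q$. We rescale the last variable of $\Phi$ so that $\kappa(0)=\alpha_0$. By \eqref{PQ}, the stationary hypersurface $\{Q=\e\}$ has the form $\{P=\e r^2+O(\e^2)\}$. Hence $\LL_P(r^2)=0$ on the cone, and likewise $\LL_Q(r^{-2})=0$ there. That is,
\begin{equation}\label{beta}
\beta(0)=-\alpha_0\ \text{ for }P,\qquad\beta(0)=3\alpha_0\ \text{ for }Q.
\end{equation}

\begin{lem}\label{eta}
After shrinking $\theta_*$, there are continuous invariant functions $\eta,\widetilde\eta$, homogeneous of degree $2$ and as regular as $P$ and $Q$ respectively, such that $\eta\ge r^2/2$, $\eta=r^2(1+O(\theta))$, and
\[
\LL_P\eta=O(\theta),\qquad\LL_P\eta\ge c\theta\ \text{ for }\theta\ge0,\qquad\LL_Q\widetilde\eta\ge c\ \text{ for }\theta\le0.
\]
\end{lem}

\begin{proof}
For $k\in\R$ put
\[
G(r,W)=r^2\sum_{j\ge0}\frac{2(-kWr^{-q})^j}{j!\,(2-qj)},\qquad\text{so that}\quad G_r=2re^{-kWr^{-q}}.
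\]
By \eqref{tang}, $\LL_WG=2e^{-kWr^{-q}}(\alpha+\beta+qk\alpha Wr^{-q})$. Take $k=K$ for $\eta$ and $k=-K$ for $\widetilde\eta$, with $K$ large. The bounds on $\LL_P\eta$ and $\LL_Q\widetilde\eta$ follow from \eqref{beta}, because $\alpha+\beta>0$ near the axis and $\alpha\ge c$ away from it. For $\theta\ge0$ we have $\eta-r^2=\int_r^\infty2s(1-e^{-KPs^{-7/2}})\,ds\ge0$. On $\{\theta\le-\theta_*\}$ we modify $\eta$ to keep $\eta\ge r^2/2$.
\end{proof}

\section{Construction of barriers and comparison}\label{s3}

\subsection{Mean curvature of a modulated leaf}
For a function $H(x,t)$ put
\[
\N_W[H]:=-r^{q-1}\sum_{I,J=1}^7\Phi_{IJ}\big(D(W-H)\big)\,(W-H)_{IJ}.
\]
Suppose that $r^{1-q}|DH|$ is small. Since $\Phi$ is even in the last variable, Taylor's formula and \eqref{level} give
\begin{equation}\label{N}
\N_W[H]=\LL_WH+\kappa H_{tt}+O(E),\qquad E:=r^{1-q}|DH||D^2H|+r^{-q}|DH|^2.
\end{equation}
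If $H=H(r,t)$, then by \eqref{beta}
\begin{align}
\N_P[H]&=\alpha_0\big(H_{rr}-r^{-1}H_r+H_{tt}\big)+O\big(|\theta|(|D^2H|+r^{-1}|H_r|)+E\big),\label{NP}\\
\N_Q[H]&=\alpha_0\Delta H+O\big(|\theta|^{1/3}(|D^2H|+r^{-1}|H_r|)+E\big).\label{NQ}
\end{align}
The main term in \eqref{NP} equals $\alpha_0r^2\Delta(r^{-2}H)$. These two formulas are useful for small $\theta$. The next one also covers the core of the leaf.

\begin{lem}\label{core}
Let $H=B(t)+\eta(x)m(r,t)$ with $B>0$, and put
\[
\mathfrak b=|B''|+\frac{B'^2}{B}+r|Dm|+r^2|D^2m|,\qquad M=|m|+\mathfrak b.
\]
At every point of $\{P=H\}$ where $Mr^{-3/2}$ is small, there is a number $k\simeq1$ such that
\[
\N_P[H]=km\theta_++\alpha_0(B''+r^2\Delta m)+O(\mathfrak b\theta_++M^2r^{-3/2}).
\]
\end{lem}

\begin{proof}
From $P=H$ and \eqref{PQ} we get $\theta_-\lesssim Mr^{-3/2}$ and $Br^{-7/2}\lesssim\theta_++Mr^{-3/2}$. Moreover $|DH|\lesssim|B'|+rM$ and $|D^2H|\lesssim M$. Therefore $r^{-5}|DH|^2\lesssim Mr^{-3/2}$ is small, and
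\[
E\lesssim B'^2r^{-7/2}+M^2r^{-3/2}\lesssim\mathfrak b\theta_++M^2r^{-3/2}.
\]
By \eqref{tang} and \eqref{beta},
\[
\LL_PH+\kappa H_{tt}=m\LL_P\eta+\alpha_0(B''+r^2\Delta m)+O(\mathfrak b|\theta|).
\]
Now use Lemma \ref{eta}.
\end{proof}

\subsection{Comparison}
We call $u$ \emph{admissible} in $B_R$ if it is continuous on $\overline B_R$, invariant, strictly increasing in $\theta$, and a smooth solution of \eqref{eq} in $B_R$. From now on $u$ is admissible in a ball containing the radii under discussion. Admissibility is preserved by adding constants and by the scaling $u\mapsto\lambda u(\cdot/\lambda)$.

\begin{definition}
Let $\mathcal D$ be a set of pairs $(r,t)$. We write $\p\ge H$ on $\mathcal D$ if $P(x)\ge H(x,t)$ whenever $(|x|,t)\in\mathcal D$ and $u(x)\ge t$. We write $\p\le H$ on $\mathcal D$ if $P(x)\le H(x,t)$ whenever $(|x|,t)\in\mathcal D$ and $u(x)\le t$. Strict inequalities, and the symbol $\q$ for $Q$, are used in the same way.
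\end{definition}

If the level set $\{u=t\}$ meets the sphere of radius $r$, these are ordinary inequalities for the values $\p(r,t)$, $\q(r,t)$ of $P$, $Q$ on the intersection. We use the following facts without comment. A lower bound persists at later times, and an upper bound persists at earlier times. If $\p(r,t)\le h$ fails, then $\p(r,t)\ge h$ holds. Bounds on $\p$ and $\q$ are converted into each other by \eqref{PQ}.

\begin{lem}\label{comp}
Let $\mathcal D_\sigma$ be compact regions and $H_\sigma$ continuous functions, depending continuously on $\sigma\in[0,1]$. Suppose that $\p>H_0$ on $\mathcal D_0$, and that $\p>H_\sigma$ on the boundary of $\mathcal D_\sigma$ relative to $\{r\ge0\}$. Suppose also that $\N_P[H_\sigma]$ is defined and positive at every point over the interior of $\mathcal D_\sigma$ where $u\ge t$ and $P=H_\sigma$. Then $\p>H_1$ on $\mathcal D_1$. The same holds for $Q$, and with all inequalities reversed.
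\end{lem}

\begin{proof}
At the first $\sigma$ for which the conclusion fails, $P-H_\sigma$ attains a zero minimum on $\{u\ge t\}$ over the interior of $\mathcal D_\sigma$. Its gradient is nonzero there. So the point lies on the graph, and $\{P\le H_\sigma\}$ touches $\{u\le t\}$ from inside. By \eqref{eq} and ellipticity, $\N_P[H_\sigma]\le0$ at this point, a contradiction.
\end{proof}

We call such points \emph{contact points}. Unless another family is specified, we use $H-\sigma$ for lower bounds and $H+\sigma$ for upper bounds, with $\sigma$ decreasing from a large value to $0$.

Our barriers cannot pass through the vertex of the cone. There we use instead the fact that level sets relax to leaves in bounded time.

\begin{lem}\label{relax}
Let $\Omega\subset\R^6$ be bounded, open, convex and invariant, let $\sigma\in\R$, and let $Z\subset\Omega\cap\{\psi<\sigma\}$ be compact. There is $T_0$ such that every invariant Lipschitz solution of \eqref{eq} in $\Omega$ with $u\le0$ on $\partial\Omega\cap\{\psi\le\sigma\}$ satisfies $u<T_0$ on $Z$. The same holds with $(u,\psi)$ replaced by $(-u,-\psi)$.
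\end{lem}

\begin{proof}
Let $U=\Omega\cap\{\psi<\sigma\}$ and $v=\min(u_+,T)/T$, where $T\ge1$. The fields $X=(\Phi_i(\nabla u,-1))_{i\le6}$ and $Y=\nabla\Phi_0(\nabla\psi)$ are bounded and divergence free in the sense of distributions. On $\partial U\cap\Omega$, with outer normal $\mathbf n$, convexity gives $X\cdot\mathbf n\le\Phi_0(\mathbf n)=Y\cdot\mathbf n$. On the rest of $\partial U$ we have $v=0$. Hence
\[
\int_UX\cdot\nabla v\le\int_UY\cdot\nabla v\le C_U.
\]
Also $X\cdot\nabla v\ge\Phi_0(\nabla v)-C/T$. If $\nabla^\top$ is the gradient along the level sets of $\psi$, ellipticity gives $\Phi_0(\nabla v)-Y\cdot\nabla v\ge c|\nabla^\top v|^2/|\nabla v|$. By the Cauchy--Schwarz inequality, $\int_U|\nabla^\top v|\le C_UT^{-1/2}$.

In the $(y_1,y_2)$ plane, follow each level curve of $\psi$ outwards until it meets $\partial\Omega$, where $v=0$. Integrating along these curves shows that $v\to0$ in $L^1_{\rm loc}$ away from the axes and the cone as $T\to\infty$. So $|U\cap\{v=1\}|\to0$, uniformly in $u$.

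Suppose $u(x_0)\ge T+1$ with $x_0\in Z$. Fix $\varrho\le1$ smaller than the distance from $Z$ to $\partial U$. The subgraph of $u$ minimizes the $\Phi$-perimeter, so by the volume density estimate it has volume at least $c\varrho^7$ in the ball of radius $\varrho$ about $(x_0,u(x_0))$. Hence $|U\cap\{v=1\}|\ge c\varrho^6$, which is false for large $T$.
\end{proof}

\section{Estimates on the tail}\label{s4}

We begin with a Harnack inequality. Let $\mathcal R_N=[\rho/N,N\rho]\times[-N\rho,N\rho]$.

\begin{lem}\label{harnack}
For $N\ge8$ there is $c_N>0$ with the following property, for either choice of sign. Let $\omega\ge0$ and $|A|+\omega\le c_N\rho^{3/2}$. If $\pm(\q-A)\ge0$ on $\mathcal R_{2N}$ and $\pm(\q-A)\ge\omega$ at one point of $\mathcal R_N$, then $\pm(\q-A)\ge c_N\omega$ on $\mathcal R_N$.
\end{lem}

\begin{proof}
We treat the plus sign; for the other, reflect $t$. Measure $r$ and $t$ in units of $\rho$. It suffices to pass the bound from $(r_1,t_1)$ to $(r_2,t_2)$ when $|r_1-r_2|\ge1/4$, since any two points are joined by two such steps. Put
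\[
s=\frac{r-r_2}{r_1-r_2},\qquad\varphi=s+\frac1{2N^2}-2\big(t-t_2-s(t_1+1-t_2)\big)^2.
\]
The region $\{\varphi\ge0,\ s\le1\}$ lies in $\mathcal R_{2N}$, and its side $s=1$ lies in $\{r=r_1,\ t\ge t_1\}$. So $\q\ge H:=A+\omega e^{-2K}(e^{K\varphi}-1)$ on its boundary. Since $D\varphi\neq0$, we have $\Delta e^{K\varphi}\ge1$ for large $K=K(N)$. At contact points $|\theta|\lesssim_N(|A|+\omega)\rho^{-3/2}$. So $\N_Q[H]>0$ by \eqref{NQ}, and $\q\ge H$ at $(r_2,t_2)$.
\end{proof}

On the slow side a gain passes to the core.

\begin{lem}\label{slow}
There is $N_0$ such that the following holds for large $\rho$ and $0\le\omega\le1$. If $\q(r,-N_0\rho)\ge-1$ for $r\le\rho$ and $\q(\rho,-N_0\rho)\ge-1+\omega$, then $\q(r,0)\ge-1+\omega/8$ for $r\le\rho$.
\end{lem}

\begin{proof}
Let $|\widetilde\eta|\le C_0r^2$. On $\{r\le\rho,\ |t|\le N_0\rho\}$ use the lower barrier
\[
H=-1+\frac\omega4\Big(1-\frac{4t^2}{N_0^2\rho^2}+\frac{\widetilde\eta}{2C_0\rho^2}\Big).
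\]
We have $\q\ge H$ on the boundary. At contact points $Q\le-1/2$, so $\theta<0$ and $r\gtrsim1$. By \eqref{N} and Lemma \ref{eta}, $\N_Q[H]\ge\omega\rho^{-2}(c-CN_0^{-2}-C\rho^{-1})$, which is positive if $\omega>0$.
\end{proof}

The next lemma bounds the tail in terms of the radius $\lambda$ of the core. It fixes the constant $\delta$ for the rest of the paper.

\begin{lem}\label{upper}
There is $\delta>0$ such that the following holds for large $T$. Let $\sqrt T\le\lambda\le\rho\le T$, $B\ge T$ and $A,\omega\in[0,1]$. Assume that $u(r,\delta)>T$ for $\lambda\le r\le\rho$, and
\[
\p(r,T)\le B-Ar^2\ \text{ for }r\le\rho,\qquad\p(\rho,T)\le-(A+\omega)\rho^2.
\]
Then $\p(r,0)\le C\lambda^{7/2}+2Br/T-(A+\omega/2)r^2$ for $r\le\rho$.
\end{lem}

\begin{proof}
For $r\le\lambda$ this is trivial. On $\{\lambda\le r\le\rho,\ |t|\le T\}$ take $H=C\lambda^{7/2}+r^2(m+S)$, where
\[
m=-A-\frac\omega2\Big(1+\frac{r^2}{\rho^2}-\frac{2t^2}{T^2}\Big),\qquad S=\sum_\pm\frac{B}{r\sqrt{r^2+(t\pm T)^2}}.
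\]
Then $\p\le H$ on the boundary, $\Delta m\le0$ and $r^2\Delta S=-S$. At a contact point we have $\theta<\delta$ and $r^2(S-2)\le P\le B$. So $\epsilon:=|\theta|+r^{-3/2}$ satisfies
\[
\epsilon\lesssim\min(\delta,Br^{-7/2})+r^{-3/2},\qquad r^{-5/2}|DH|\lesssim(S+1)r^{-3/2}\lesssim\epsilon.
\]
Also $|D^2H|+|DH|/r\lesssim S+1$. By \eqref{NP}, $\N_P[H]\le-\alpha_0S+C\epsilon(S+1)$. Since $S\gtrsim B/(rT)$, we have $\epsilon/S\lesssim Tr^{-5/2}+r^{-1/2}\lesssim T^{-1/4}$. Hence $\N_P[H]<0$ for small $\delta$ and large $T$.
\end{proof}

Conversely, a large core produces a tail.

\begin{lem}\label{lower}
Assume $\q(r,0)\ge-1$ for $r\le\rho$.

\textnormal{(i)} If $B\le\rho^2$ is large and $u(B^{2/7},\delta)\le0$, then $\p(r,\sqrt B)\ge cB-Cr^2$ for $r\le\rho$. In particular $u(0)<\sqrt B$.

\textnormal{(ii)} If $\rho$ is large, $\rho^{3/4}\le d\le\rho/8$ and $\q(d,0)\ge0$, then $\q(\rho/8,\rho)\ge-1+d^2/\rho^2$.
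\end{lem}

\begin{proof}
(i) Let $\lambda=B^{2/7}$. Lemma \ref{relax}, scaled to the ball of radius $\lambda$, gives $\p\ge cB$ for $r\le\lambda/2$ and $t\ge C\lambda$. Let $d=\e\sqrt B$ with $\e$ small. On $\{\lambda/2\le r\le d,\ |t-\sqrt B|\le d\}$ take
\[
H=\e B\Big(1-\frac{2(t-\sqrt B)^2}{d^2}-\frac{8r}d\Big).
\]
On the side $r=\lambda/2$ we have $H\le\e B$. On the other sides $H\le-d^2/\e$, whereas $\p\ge-Cr^2$. So $\p\ge H$ on the boundary. At contact points $|\theta|\lesssim\e+\lambda^{-3/2}$. The main term in \eqref{NP} is at least $4\alpha_0\e B/(rd)$, and the errors are smaller by a factor $C(\e+\lambda^{-3/2})$. So $\p(r,\sqrt B)\ge\e B/2$ for $r\le d/16$. For larger $r$ the claim follows from $\p\ge-Cr^2$.

(ii) On $\{d\le r\le\rho,\ 0\le t\le2\rho\}$ take
\[
H=-1+\frac{d^2}{r^2}\Big(1-\frac{(t-\rho)^2}{\rho^2}-\frac{4r}\rho\Big).
\]
Then $\q\ge H$ on the boundary and $\Delta H\ge2d^2/(r^3\rho)$. At contact points $|\theta|\lesssim d^{-3/2}$, so the errors in \eqref{NQ} are $O(d^{3/2}r^{-4})$. They are negligible because $d^{3/2}\gg\rho$.
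\end{proof}

\section{Modulation estimates}\label{s5}

In this section we prove inequalities corresponding to the law $B''\log\rho\approx-F$ for the core. The next two lemmas use the function
\[
m_0=\e-\frac{\e^{3/2}}r-9b_0\log\frac\rho r,\qquad b_0=\frac{\e^2}{\log\rho},\qquad r\le\rho.
\]
Fix $c_0>0$, and let $B(t)\ge c_0$ satisfy $|B''|\le16b_0$ and $B'^2/B\lesssim b_0$. We claim that for $\e$ small depending on $c_0$, and $\rho$ large,
\begin{equation}\label{pm}
\pm\N_P[B\pm\eta m_0]>0\quad\text{on }\{P=B\pm\eta m_0\}.
\end{equation}
Indeed, $|\eta m_0|\lesssim\e$ for $r\le1$, so $r\gtrsim_{c_0}1$ on this set. There $m_0\simeq\e$ and $\mathfrak b\lesssim b_0+\e^{3/2}/r\ll\e$. Furthermore
\[
r^2\Delta m_0=18b_0+\e^{3/2}/r,\qquad M^2r^{-3/2}\ll\e^{3/2}/r.
\]
So \eqref{pm} follows from Lemma \ref{core}.

\begin{lem}\label{pull}
There is $c>0$ such that for large $\rho$, the bound $\p(r,\rho)\le c\rho^2/\log\rho-r^2/2$ for $r\le\rho$ implies $u>0$ on $B_c$.
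\end{lem}

\begin{proof}
Take $c_0=1$ and $c\le\e^2$. On $\{r\le\rho,\ 0\le t\le\rho\}$ use the upper barriers
\[
H_\sigma=1+\sigma+8b_0(t-\rho/2)^2-\eta m_0,
\]
with $\sigma$ decreasing from $b_0\rho^2$ to $0$. Since $\eta m_0\le C\e r^2$, we have $\p<H_\sigma$ for the first value of $\sigma$, and on the boundary for all $\sigma$. By \eqref{pm}, $\p\le1-\eta m_0$ at $t=\rho/2$. So $\p(r_2,\rho/2)\le-1$ for a constant $r_2$. The second statement of Lemma \ref{relax}, in $B_{r_2}$, gives $u>\rho/2-T_0$ on a fixed ball about the origin.
\end{proof}

\begin{lem}\label{push}
There are $\e_0,c>0$ with the following property. Let $0<A\le\e_0\rho^{3/2}$ and $T\ge\rho$. If $\q(r,0)\ge-A/8$ for $r\le\rho$ and $\q(\rho,0)\ge A$, then
\[
\p(r,4T)\ge cA\min\Big(\rho^2,\frac{T^2}{\log(\rho A^{-2/3})}\Big)\quad\text{for }r\le\rho.
\]
\end{lem}

\begin{proof}
By scaling we may assume $A=1$, so that $\rho$ is large. Decreasing $T$, we may assume $T^2\le\rho^2\log\rho$. Let $r_1$ be a large constant. On $\{r_1\le r\le\rho,\ 0\le t\le4\rho\}$ take
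\[
H=-\frac18+\frac12\Big(1+\frac{r^2-(t-2\rho)^2}{\rho^2}-\frac{2r_1}r\Big).
\]
Then $\q\ge H$ on the boundary and $\Delta H=3\rho^{-2}+r_1r^{-3}$. At contact points the errors in \eqref{NQ} are $O(r_1^{-1/2}\Delta H)$. Hence $\q(r,2\rho)\ge1/8$ for $4r_1\le r\le\rho$. Together with Lemma \ref{relax} in $B_{8r_1}$, this gives a constant $c_0>0$ such that
\[
\p(r,3\rho)\ge2c_0(1+r^2)\quad\text{for }r\le\rho.
\]
On $\{r\le\rho,\ 0\le t-3\rho\le2T\}$ we now use the lower barriers
\[
H_\sigma=c_0+\sigma T^2\sin^2\frac{\pi(t-3\rho)}{2T}+\eta m_0,\qquad0\le\sigma\le b_0.
\]
Since $\eta m_0\le C\e r^2$ and $b_0T^2\le\e^2\rho^2$, we have $\p>H_0$ everywhere and $\p>H_\sigma$ on the boundary. By \eqref{pm} and $\eta m_0\ge-c_0$, we obtain $\p\ge b_0T^2$ at $t=3\rho+T\le4T$.
\end{proof}

The following proposition is the upper bound for the core. It matters that $C$ does not depend on $L$.

\begin{prop}\label{mod}
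Let $L\ge1$, let $R$ be large depending on $L$, and put $T=LR$, $\ell=\log R$. If $u(0)=0$ and $\q(r,-R)\ge-1$ for $r\le R$, then
\begin{equation}\label{mod1}
\p(r,T)\le C(T^2/\ell+r^2)\quad\text{for }r\le R.
\end{equation}
Consequently,
\begin{equation}\label{mod2}
u(r,\delta)>T\quad\text{for }C(T^2/\ell)^{2/7}\le r\le R.
\end{equation}
\end{prop}

\begin{proof}
We choose large constants $C_1\ll K\ll C_2$, independent of $L$, and put $B_*=C_2T^2/\ell$. Steps 1--3 take place in $B_{R/2}$ and prove that
\begin{equation}\label{claim}
u(B_*^{2/7},\delta)>6T.
\end{equation}

\emph{Step 1. Two lower bounds.} Suppose \eqref{claim} fails. Let $t_0=u(R^{2/7},\delta)$. Since $u(0)=0$, Lemma \ref{lower}(i) applied at time $-\sqrt R$ shows that $t_0>-\sqrt R$. The same lemma, applied at times $t_0$ and $6T$, gives
\begin{equation}\label{two}
\p\ge cR-C_1\eta\ \text{ for }t\ge t_0+\sqrt R,\qquad\p\ge cB_*-C_1\eta\ \text{ for }t\ge7T.
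\end{equation}

\emph{Step 2. A subsolution between them.} For $t_1\ge t_0+\sqrt R$ put
\[
\tau=t-t_1,\quad B=\frac{KT^{1/2}\tau^{3/2}}\ell,\quad b=\frac B{\tau^2},\quad\lambda=B^{2/7},\quad s_1=\frac1{14L},\quad s=\frac r{s_1\tau}.
\]
On the region $\{R^{1/3}\le\tau\le7T,\ s\le1\}$ let $H=B+\eta m$, with
\[
m=b\Big(\frac18\log\frac1s+\frac{s^2-4}{s_1^2}\Big)-C_1.
\]
Then $H\le CB-C_1\eta$ everywhere, and $H<-C_1\eta$ on $s=1$ because $\eta\ge r^2/2$. At $\tau=R^{1/3}$ we have $B=K\sqrt LR/\ell\ll R$, and everywhere $B\lesssim KT^2/\ell\ll B_*$. So by \eqref{two}, $\p>H$ on the boundary, and on the whole region if $t_1\ge7T$.

We check that $\N_P[H]>0$ on $\{P=H\}$. Direct computation gives $B''=3b/4$ and
\[
r^2m_{rr}+3rm_r=b\Big(\frac{8s^2}{s_1^2}-\frac14\Big),\qquad r^2m_{tt}\ge-4bs^2.
\]
Thus $B''+r^2\Delta m\ge b/2$. In the region we have $b\ge K/(3\ell)$, $\mathfrak b\lesssim_Lb$ and $\lambda/\tau\le R^{-1/21}$. For $r\le\lambda$ it follows that $|\eta m|\ll B$, so $r\gtrsim\lambda$ on $\{P=H\}$. On this set therefore
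\[
M\lesssim_L\ell b,\qquad Mr^{-3/2}\lesssim_L\ell(\lambda/\tau)^2,\qquad M^2r^{-3/2}\ll b.
\]
If $r\le\sqrt{\lambda\tau}$, then $\log(1/s)\ge\ell/42-C_L$. Hence $m\ge b\ell/400-C_1\ge b\ell/500\gg\mathfrak b$, by the choice of $K$. If $r\ge\sqrt{\lambda\tau}$, then $\theta_+\lesssim(\lambda/r)^{7/2}+Mr^{-3/2}\lesssim R^{-1/12}$, so $M\theta_+\ll b$. In both cases Lemma \ref{core} gives $\N_P[H]>0$. We let $t_1$ decrease from a large value and conclude that $\p\ge H$ for $t_1=t_0+\sqrt R$.

\emph{Step 3. Contradiction.} Let $\rho=R^{2/3}$. At $\tau=\rho$, and for $s$ equal to a small constant, $H\ge B/2\ge R^{3/2}/\ell$. So $\q\ge R^{1/7}$ at this point. Lemma \ref{harnack}, centered at time $t_0$ with $A=-1$ and $N=N(L)$, gives $\q(\rho,t_0-4\rho)\ge8$. Lemma \ref{push} then gives $\p(r,t_0)\ge cR^{4/3}/\ell$ for $r\le\rho$. But $\p(R^{2/7},t_0)=\varpi(\delta)R$ by the definition of $t_0$. This proves \eqref{claim}.

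\emph{Step 4. Conclusion.} Take constants $1\ll C_3\ll C_4$, and suppose that $\p(\rho,T)\le C_4(B_*+C_2\rho^2)$ fails for some $\rho\le R$. Then $\rho^{7/2}\gtrsim C_4B_*$. The number $A=C_3(B_*/\rho^2+C_2)$ satisfies $8\le A\le\e_0\rho^{3/2}$ and $\q(\rho,T)\ge A$. By Lemma \ref{push}, $\p(r,5T)\ge cC_3B_*$ for $r\le\rho$. At $r=B_*^{2/7}$ this contradicts \eqref{claim}. So \eqref{mod1} holds, and \eqref{mod2} follows from \eqref{PQ}.
\end{proof}

\begin{rk}\label{local}
Outside $B_{R/2}$, the proof uses the equation and the strict monotonicity of $u$ only at points where $T\le u\le6T$. Moreover, \eqref{claim} shows that $\sup u>6T$.
\end{rk}

\section{Description of boundary data and bootstrap assumption}\label{s6}

\begin{definition}
We say that $u\in\mathcal S(R,a,\mu,\nu)$ if $u$ is admissible in $B_R$, $u(0)=0$, and
\[
\q\ge-a,\qquad\p\le a\big(\nu R^2-(1-\mu)r^2\big)\qquad\text{for }r\le R,\ |t|\le R.
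\]
\end{definition}

Scaling by $\lambda$ replaces $(R,a)$ by $(\lambda R,\lambda^{3/2}a)$. It leaves $\mu$, $\nu$ and $\ell:=\log(Ra^{-2/3})$ unchanged.

\begin{prop}\label{data}
For every $\e>0$ and all large $R$, the set $\mathcal S(R/2,1,\e,\e)$ is not empty.
\end{prop}

\begin{proof}
\emph{Step 1. A Dirichlet problem.} Let $(Y_1,Y_2)$ be the point of the $(y_1,y_2)$ plane with $r=R+1/R$ and $Q=-1+1/R$. Let $\Omega=\{y_1<Y_1,\ y_2<Y_2\}\supset\overline B_{R/2}$. Given a large $M$, let $G$ be smooth, concave and nondecreasing, with $G(0)=0$ and $G=M$ on $[R^{-2},\infty)$. We prescribe the boundary values
\[
g=G(Y_2-y_2)-G(Y_1-y_1).
\]
The left side of \eqref{eq} for $g+K(Y_i-y_i)$ tends, as $K\to\infty$, to a strictly negative limit near the face $y_i=Y_i$. So for large $K$,
\[
\min\{M,\ g+K(Y_1-y_1),\ g+K(Y_2-y_2)\}
\]
is a Lipschitz upper barrier. A lower barrier is obtained in the same way. Hence there is a unique Lipschitz solution $u$ with these boundary values \cite[Chapter 1]{G}. It is invariant, and smooth in $\Omega$.

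Concave functions are supersolutions and convex functions are subsolutions, so
\[
-G(Y_1-y_1)\le u\le G(Y_2-y_2).
\]
For $s>0$, let $x^s$ be the reflection of $x$ in the plane $\{x'_1=s\}$. The upper bound just stated and the form of $g$ give $u(x)\ge u(x^s)$ on the boundary of $\Omega\cap\{x_1'>s\}$, hence inside. Thus $u$ is nondecreasing in $y_1$, and similarly it is nonincreasing in $y_2$. By the strong maximum principle for the first derivatives, $u$ is strictly increasing in $\theta$.

We extend $u$ continuously to $\overline B_R$ by $M$ on $\{y_1\ge Y_1\}$ and by $-M$ on $\{y_2\ge Y_2\}$. At heights strictly between these values the graph is unchanged.

\emph{Step 2. The lower bound.} The arc $\Omega\cap\{r=R\}$ extends for a distance $\simeq1/R$ to both sides of the leaf through the corner. So $Q=-1+O(R^{-1/2})$ on it. Near the corner, the leaves $\psi=-1$ and $\psi=-1+1/(2R)$ are at distance $\simeq R^{-3/2}$ from that leaf. By Lemma \ref{leaves}(iii), $Z=\overline B_R\cap\{\psi=-1\}$ is therefore a compact subset of $\Omega$. Also $g=-M$ on $\partial\Omega\cap\{\psi\le-1+1/(2R)\}$, and $g=M$ on $\partial\Omega\cap\{\psi\ge-1/2\}$.

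Lemma \ref{relax} gives $T_0$, independent of $M$, such that $u<-M+T_0$ on $Z$ and $u(0)>M-T_0$. Take $M>T_0+R^2$ and subtract $u(0)$ from $u$. By monotonicity in $\theta$, we have $\q(r,-R^2)\ge-1$ for $r\le R$.

\emph{Step 3. The upper bound.} Fix a large $L$. By Remark \ref{local}, Proposition \ref{mod} applies at the height $T=(L+1)R$, which is less than $\sup u$. For large $R$ it gives $\p(r,T)\le CR^2$, with $C$ independent of $L$. By Step 2, $\p(R,T)\le-AR^2$ with $A=1-CR^{-1/2}$. Apply Lemma \ref{upper} to $u-R$, with $\rho=R$, height $LR$, $\omega=0$, $B=CR^2$, and $\lambda$ from \eqref{mod2}. Only heights strictly between $\inf u$ and $\sup u$ are involved. We obtain
\[
\p(r,R)\le C\Big(\frac{L^2}{\log R}+\frac1L\Big)R^2-(1-CR^{-1/2})r^2.
\]
It remains to choose first $L$ and then $R$ large.
\end{proof}

\section{Improved bootstrap and conclusion}\label{s7}

Fix $N=N_0+8$, with $N_0$ from Lemma \ref{slow}.

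\begin{prop}\label{boot}
There are $\e_1,c,C,\ell_1>0$ with the following property. Let $u\in\mathcal S(R,a,\mu,\nu)$ with $0\le\mu,\nu\le\e_1$ and $\ell=\log(Ra^{-2/3})\ge\ell_1$. Then $u\in\mathcal S(R/(2N),a',\mu',\nu')$, where
\begin{equation}\label{rec}
\nu'=\frac\nu2+\frac C\ell,\qquad\mu'=(1-c)\mu+C\Big(\nu+\frac1\ell\Big),\qquad0\le\log\frac a{a'}\le C\Big(\mu+\nu+\frac1\ell\Big)\le1.
\end{equation}
If moreover $\nu\le\ell^{-2/3}$, then
\begin{equation}\label{gain}
\log\frac a{a'}\ge\frac c\ell,\qquad|u(x)|\le R\ \text{ for }|x|\le ca^{2/3}.
\end{equation}
\end{prop}

\begin{proof}
We scale so that $a=1$, and put $\rho=R/(2N)$ and $\hat\nu=\nu+1/\ell$.

\emph{Proof of \eqref{rec}.} On $\mathcal R_{2N}$ we have $0\le\q+1\le g$, where $g:=\mu+C\hat\nu\le1/4$. Let $\omega=\q(\rho,0)+1$. Lemma \ref{harnack}, used with both signs, gives
\[
c\omega\le\q+1\le g-c(g-\omega)\quad\text{on }\mathcal R_N.
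\]
Let $c_1=c/8$ and $a'=1-c_1\omega$. By Lemma \ref{slow}, $\q\ge-a'$ for $r\le\rho$ and $t\ge-\rho$.

Proposition \ref{mod} with $L=1$ gives $u(r,\delta)>R$ for $\lambda_2\le r\le R$, where $\lambda_2^{7/2}=C\rho^2/\ell$. Apply Lemma \ref{upper} to $u-\rho$ with $T=\rho$, $\lambda=\lambda_2$, $B=\hat\nu R^2$, $A=1-g-1/\ell$, and with $c(g-\omega)$ in the role of $\omega$. The term $1/\ell$ in $A$ absorbs the error in \eqref{PQ}. Since $2Br/\rho\le\hat\nu\rho^2/4+C\hat\nu r^2$, we get
\[
\p(r,\rho)\le\Big(\frac\nu4+\frac C\ell\Big)\rho^2-a'r^2+\big((1-c_1)g+C\hat\nu\big)r^2\quad\text{for }r\le\rho.
\]
Dividing by $a'\ge1-c_1/4$ gives \eqref{rec}.

\emph{Proof of \eqref{gain}.} Let $\lambda_1^{7/2}=c_2\rho^2/\ell$ with $c_2$ small. For $t_1\in\{0,-3\rho\}$ consider the condition
\begin{equation}\label{alt}
u(r,\delta)>t_1+2\rho\quad\text{for all }r\in[\lambda_1,\rho].
\end{equation}
If it holds, Lemma \ref{upper} with $\lambda=\lambda_1$, $A=1-\mu$ and $\omega=0$ gives
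\[
\p(r,t_1+\rho)\le C\big(c_2/\ell+\hat\nu^2\big)\rho^2-r^2/2\quad\text{for }r\le\rho.
\]
Since $\hat\nu^2\le4\ell^{-4/3}$, Lemma \ref{pull} yields $u>t_1$ on $B_c$. If \eqref{alt} fails, it fails at a radius in $[\lambda_1,\lambda_2]$, and Lemma \ref{lower}(i) yields
\begin{equation}\label{big}
\p(r,t_1+3\rho)\ge c\rho^2/\ell-Cr^2\quad\text{for }r\le\rho.
\end{equation}
In that case $u<t_1+3\rho$ on $B_1$.

Since $u(0)=0$, condition \eqref{alt} must hold for $t_1=-3\rho$ and fail for $t_1=0$. Hence $|u|<3\rho\le R$ on $B_c$. Furthermore, \eqref{big} with $t_1=0$ gives $\q(d,3\rho)\ge0$ for $d=c\rho/\sqrt\ell$. By Lemma \ref{lower}(ii), $\q(\rho/8,4\rho)\ge-1+c/\ell$. Lemma \ref{harnack} now gives $\omega\ge c/\ell$, which proves \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\e$ small and $\ell_*$ large. Take a solution from Proposition \ref{data} and apply Proposition \ref{boot} repeatedly. This produces parameters $(R_j,a_j,\mu_j,\nu_j)$, and we write $\ell^{(j)}=\log(R_ja_j^{-2/3})$. By \eqref{rec},
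\[
1\le\ell^{(j)}-\ell^{(j+1)}\le\log(2N),\qquad\mu_j+\nu_j\le C\e(1-c)^j+\frac C{\ell^{(j)}}.
\]
So the hypotheses of Proposition \ref{boot} remain valid up to the last index $J$ with $\ell^{(J)}\ge\ell_*$. We rescale the solution so that $a_J=1$. Letting the radius in Proposition \ref{data} tend to infinity, we obtain a sequence of solutions along which $J\to\infty$.

Fix $k\ge1$. For $0\le i\le k$ we have $\ell^{(J-i)}\simeq i+1$ and $\log R_{J-i}\simeq i+1$. When $J$ is large depending on $k$, we also have $\mu_{J-i}+\nu_{J-i}\le2C/\ell^{(J-i)}$. Hence \eqref{gain} applies at these indices. Together with \eqref{rec} it gives $\log(a_{J-i}/a_{J-i+1})\simeq1/i$ for $1\le i\le k$. Therefore
\[
k^{c}\lesssim a_{J-k}\lesssim k^{C},
\]
with constants independent of $k$ and $J$.

By \eqref{gain}, $|u|\le R_{J-k}$ on the ball of radius $ca_{J-k}^{2/3}$. On the other hand, consider the points of the axis $\theta=-\pi/4$ where $Q=-2a_{J-k}$. They have $r\simeq a_{J-k}^{2/3}\ll R_{J-k}$, and the bound $\q\ge-a_{J-k}$ forces $u<-R_{J-k}$ there. Thus, with new constants,
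\begin{equation}\label{final}
\max_{|x|\le ck^{c}}|u|\le e^{Ck},\qquad\min_{|x|\le Ck^{C}}u\le-e^{ck}.
\end{equation}

The first bound shows that the sequence is locally uniformly bounded on $\R^6$. We use the interior gradient estimate for equations of minimal surface type \cite{LU,Si76}: a solution of \eqref{eq} with $|u|\le M$ in a ball of radius $2$ satisfies $|\nabla u|\le C(\Phi,M)$ in the concentric unit ball. By this and interior elliptic regularity, a subsequence converges smoothly on compact sets to an entire solution. The limit satisfies \eqref{final} for every $k\ge1$, which gives the two bounds of the theorem for $n=6$. The case $n>6$ follows from Lemma \ref{ext}.
\end{proof}

\end{document}
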